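# Pulled and pushed fronts of an FKPP equation with fluctuating selection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Fisher–KPP equation whose selection coefficient is perturbed by space-time white noise of arbitrary strength $\sigma$, and prove a dichotomy. Either the wave speed is the one predicted by the linearisation, or there is a unique stochastic travelling wave, which attracts all steep initial data and whose position rescales to a non-degenerate Brownian motion. For the classical nonlinearity $ru(1-u)$ both cases occur: for weak noise the speed is exactly $\sqrt{2r-\sigma^4/12}$, while strong noise makes the front pushed. The second alternative also describes weakly perturbed bistable fronts for all times.

## 1 Introduction

The Fisher–KPP equation $\partial_tu=\frac12\Delta u+ru(1-u)$ describes the spread of a favoured genetic type along a line. Its front is *pulled*: it moves at the speed $\sqrt{2r}$ dictated by the linearisation at $u=0$. Rosati and Tóbiás [RT] showed that this principle survives when selection acts through random events that hit the whole line at once, provided $r$ is replaced by a quenched growth rate. They name spatially localised events as a further goal, and they leave open the existence of a travelling wave and the finer behaviour of the front.

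We address these questions in the diffusive regime of localised selection. If the events are small and frequent, and may favour either type, their cumulative effect is formally a space-time white noise $\xi$. This leads to the Itô equation
$$\partial_tu=\tfrac12\Delta u+u(1-u)\big(\mathfrak r(u)+\sigma\xi\big),\qquad (t,x)\in(0,\infty)\times\mathbb R. \tag{1.1}$$
A constant mean selection $\mathfrak r\equiv r$ gives the Fisher–KPP equation, and $\mathfrak r(u)=u-a$ gives the stochastic Nagumo equation. The linearisation at zero is the stochastic heat equation, with quenched growth rate $\mathfrak r(0)-\sigma^4/24$. It predicts the speed
$$\mathfrak s_{\rm lin}=\sqrt{\big(2\mathfrak r(0)-\sigma^4/12\big)_+}\,.$$

We show that when the favoured type invades, as it always does for positive $\mathfrak r$, there is a wave speed $\mathfrak s\ge\mathfrak s_{\rm lin}$. Our main result is that the strict inequality $\mathfrak s>\mathfrak s_{\rm lin}$ alone determines the long-time behaviour: the front has bounded width, converges to a unique stochastic wave, and has Gaussian fluctuations of order $\sqrt t$. No smallness of the noise is needed. In contrast with [RT], the strict inequality does occur for the concave nonlinearity $ru(1-u)$.

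The usual tools are not available here. The noise destroys monotonicity in $x$, the solution has no compact interface, and for fixed $\sigma$ it does not stay close to a deterministic wave. Our argument has two main steps.

First, we couple two solutions by shifting the noise in proportion to their difference. This damps the difference wherever the equation is nonlinear. What remains spreads no faster than the linearised equation, and so falls behind a pushed front. The resulting stability estimate replaces the spectral gap of the deterministic theory.

Second, a front can outrun its linearisation only if its leading edge is often of order one. Each time this happens, the noise has a chance to create a large island of the favoured type there. These islands fill the region behind the edge, which bounds the width.

### 1.1 Related literature

Convergence to deterministic bistable and pushed fronts is due to Fife and McLeod [FM] and Rothe [Rot]. For noise that depends on time only, see [RT, MM, LWH] for the position of the front and [TW] for travelling waves. Nolen [Nol] proved an invariance principle for bistable and ignition fronts in a static random medium.

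For Wright–Fisher noise $\sqrt{u(1-u)}\,\xi$, the interface is compact. Travelling waves and their speeds are studied in [MS, MMQ, MMR], and fluctuations of pushed fronts in the small-noise limit in [EFHP].

Noise of the form $u(1-u)\dot W$, coloured in space, arises from the spatial $\Lambda$-Fleming–Viot process with fluctuating selection [BEK]. The closest rigorous results on fronts with such noise are perturbative. Hamster and Hupkes [HH1, HH2] track bistable waves for small $\sigma$ on long but finite time intervals, and compute formal expansions for a limiting speed and profile; see also the survey [Kue]. Physicists predict diffusive wandering for pushed fronts, subdiffusive wandering for pulled ones, and noise-induced transitions between the two [ACRS, RRC, TRCS]. To our knowledge, neither the diffusive behaviour nor the transition had been proved at fixed strength of a noise of this type.

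We borrow several methods: asymptotic coupling through Girsanov's theorem [HMS], fractional moments for directed polymers [CV], Mueller's halving argument [Mue], and a restart argument in the spirit of Kuczek [Kuc].

### 1.2 Structure of the paper

Section 2 states the results and reduces them to later propositions. Section 3 treats linear equations, and Section 4 contains the invasion and coupling estimates. Section 5 identifies the wave speed. Section 6 is devoted to pushed fronts.

### 1.3 Notations

A *profile* is a measurable function $u:\mathbb R\to[0,1]$. We write $H_y=\mathbf 1_{(-\infty,y]}$, $H=H_0$, and
$$\Gamma(u,y)=\int_{-\infty}^y(1-u),\qquad m(u)=\int(u-H),\qquad [w](y)=\int_y^{y+1}|w|.$$
Thus $m(u)$ is the position of the front, and $\hat u=u(\cdot+m(u))$ is the centred profile. The heat semigroup of $\frac12\Delta$ is $P_t$, with kernel $p_t$. The norm of $L^p(\Omega)$ is $\|\cdot\|_p$, and that of $L^1(\mathbb R)$ is $\|\cdot\|_{L^1}$. For a closed interval $I$, possibly a point or a half-line, $I^{+a}$ is its closed $a$-neighbourhood. Constants $c,C>0$ may change from line to line.

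## 2 Setting and main results

### 2.1 The model

We assume $\sigma>0$, $\mathfrak r\in C^2([0,1])$ and $\mathfrak r(1)>0$. We set
$$f(u)=u(1-u)\mathfrak r(u),\qquad \kappa=\mathfrak r(0)_+,\qquad\lambda=\kappa-\sigma^4/24,$$
so that $\mathfrak s_{\rm lin}=\sqrt{2\lambda_+}$.

We use the following standard facts [Mue, Shi]. For every initial profile, (1.1) has a unique mild solution, with values in $[0,1]$. It is a strong Markov process for the filtration $(\mathcal F_t)$ of the noise. It is increasing in $u_0$, and its law commutes with translations and reflections. For $t,t'\ge\frac12$, uniformly in $u_0$,
$$\|u_t(x)-u_{t'}(x')\|_p\le C_p\big(|x-x'|^{1/2}+|t-t'|^{1/4}\big). \tag{2.1}$$

**Definition 2.1.** A number $v>0$ is an *invasion speed* if $\Gamma(u_t,vt)\to0$ in probability as $t\to\infty$, whenever the initial condition, which may depend on $t$, satisfies $\Gamma(u_0,0)\to0$. We let $\mathfrak s$ be the supremum of the invasion speeds, with $\mathfrak s=0$ if there is none.

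The bound $\mathbb Eu_t\le e^{Ct}P_tu_0$ shows that $\mathfrak s<\infty$.

**Definition 2.2.** A profile is *steep* if $\Gamma(u,0)+\int_0^\infty e^{\mathfrak sx}u(x)\,dx<\infty$. A *stochastic travelling wave* is a probability measure on steep centred profiles that is invariant for the Markov process $\hat u_t$.

### 2.2 Main results

Our first result shows that $\mathfrak s$ is the wave speed in the sense of [RT].

**Theorem 2.3.** *If $\min\mathfrak r>0$, then $\mathfrak s>0$ for every $\sigma$. Whenever $\mathfrak s>0$, we have $\mathfrak s\ge\mathfrak s_{\rm lin}$, and for every steep $u_0$ and $x\in\mathbb R$, in probability,*
$$\frac{m(u_t)}t\to\mathfrak s,\qquad u_t(x+vt)\to\begin{cases}1,&v<\mathfrak s,\\0,&v>\mathfrak s.\end{cases}$$

*Proof.* The two lower bounds on $\mathfrak s$ are Lemma 5.4 and Proposition 5.2. For $v<\mathfrak s$ we have $\Gamma(u_t,vt)\to0$, by Definition 2.1 applied to $u_0(\cdot-\sqrt t)$. For $v>\mathfrak s$, Proposition 5.3 gives $\int_{vt}^\infty u_t\to0$. This yields the limit of $m(u_t)/t$. The pointwise limits follow from $\mathbb E[u_t\mid\mathcal F_{t-1}]\le CP_1u_{t-1}$ and the same bound for $1-u$. ∎

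We call the front *pulled* if $\mathfrak s=\mathfrak s_{\rm lin}>0$ and *pushed* if $\mathfrak s>\mathfrak s_{\rm lin}$. The following is our main result.

**Theorem 2.4.** *Suppose that the front is pushed.*

1. *There is a unique stochastic travelling wave $\pi$. For every steep $u_0$, the centred profile $\hat u_t$ converges in law to $\pi$, for the $L^1$ distance.*
2. *If $U$ has law $\pi$, then $\mathfrak s=\mathbb E\int f(U)\,dx$, and*
$$\mathbb P\Big(\int_{|x|>k}|U-H|>e^{-ck}\Big)\le Ce^{-ck}\qquad\text{for all }k\ge0.$$
3. *There is $\mathfrak d\in(0,\infty)$ such that, for every steep $u_0$, the process*
$$\Big(\frac{m(u_{Tt})-\mathfrak sTt}{\sqrt{\mathfrak dT}}\Big)_{t\ge0}$$
*converges in law, locally uniformly, to a standard Brownian motion as $T\to\infty$.*

*Proof.* Points 1 and 2 are Proposition 6.3, and point 3 is Proposition 6.4. Both rest on the coupling of Proposition 4.5 and the width estimate of Proposition 6.1. ∎

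The last result shows that both alternatives occur.

**Theorem 2.5.**

1. *Let $\mathfrak r\equiv r>0$. There are universal constants $\frac1{24}<\varrho_1\le\varrho_2<\infty$ such that the front is pushed if $r<\varrho_1\sigma^4$, and pulled, with $\mathfrak s=\sqrt{2r-\sigma^4/12}$, if $r\ge\varrho_2\sigma^4$.*
2. *Let $f$ be bistable with $\int_0^1f>0$, or let $\min\mathfrak r>0$ and the minimal deterministic wave speed exceed $\sqrt{2\mathfrak r(0)}$. Then the front is pushed for all sufficiently small $\sigma$.*

*Proof.* For constant $\mathfrak r$, scaling gives $\mathfrak s(r,\sigma)=\sigma^2\mathfrak s(r\sigma^{-4},1)$. By Lemma 5.4, $\mathfrak s(r,1)\ge cr$ for $r\le1$. This exceeds $\mathfrak s_{\rm lin}$ for all $r$ below some $\varrho_1>\frac1{24}$. The pulled range follows from Proposition 5.6 by scaling. Point 2 follows from Lemma 5.5. ∎

**Remark 2.6.** We do not prove that one can take $\varrho_1=\varrho_2$, and we make no claim about the fluctuations of pulled fronts. If $\mathfrak r$ changes sign and $\sigma$ is not small, $\mathfrak s>0$ is a hypothesis.

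## 3 Linear estimates

### 3.1 Moments

Consider, with bounded predictable coefficients,
$$\partial_tw=\tfrac12\Delta w+\alpha w+\beta w\xi,\qquad w_0\ge0. \tag{3.1}$$
The solution is non-negative, also when a non-negative source is added [Shi]. The functions $u$ and $1-u$ solve equations of this type. So does the difference of two solutions of (1.1), whose modulus is therefore at most the solution of (3.1) started from $|u_0-u_0'|$.

**Lemma 3.1.** *Let $\alpha\le\Lambda$, $|\beta|\le\Lambda$, $t\le t_0$ and $p\ge2$. With $C=C(\Lambda,t_0,p)$:*

1. *$\mathbb Ew_t\le e^{\Lambda t}P_tw_0$ and $\|w_t(x)\|_p\le CP_tw_0(x)$.*
2. *If also $\alpha\ge-\Lambda$, then $\|w_t(x)-P_tw_0(x)\|_p\le Ct^{1/4}P_tw_0(x)$, and $\mathbb E\langle w_t,\nu\rangle^{-p}\le C\langle P_tw_0,\nu\rangle^{-p}$ for every measure $\nu\ge0$.*

*Proof.* By monotone convergence we may take $w_0$ bounded and $\nu$ finite. The first bound follows by taking expectations. The Brownian bridge density gives
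$$P_sw_0(y)\,P_{t-s}\nu(y)\le\big(s\wedge(t-s)\big)^{-1/2}\langle P_tw_0,\nu\rangle. \tag{3.2}$$
Bound $\alpha w$ by $\Lambda w$ in the mild equation. By the Burkholder inequality and (3.2), the function $g(t)=\sup_x\|w_t(x)\|_p/(P_tw_0(x)+\varepsilon)$ satisfies
$$g(t)^2\le C+C\int_0^t\big(s\wedge(t-s)\big)^{-1/2}g(s)^2\,ds .$$
Gronwall's lemma proves point 1. Inserting it into the mild equation gives the first bound of point 2.

The process $A_s=e^{\Lambda s}\langle w_s,P_{t-s}\nu\rangle$ is a continuous submartingale. By point 1 and (3.2), for a stopping time $S$ the increment of its bracket over $[S,S+h]$ has conditional mean at most $C\sqrt h\,A_S^2$. So $A$ halves during this interval with conditional probability at most $C\sqrt h$. The $j$-th halving time $S_j$ therefore satisfies
$$\mathbb P(S_j\le t)\le e^{at}\big(C\sqrt h+e^{-ah}\big)^j\qquad\text{for all }a,h>0.$$
Choosing $h$ and $a$ so that the bracket is at most $4^{-p}$ gives the negative moments. ∎

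### 3.2 Quenched growth rate

Let $Z(s,y;t,x)$ be the Green's function of (3.1) with $\alpha=0$ and $\beta=\sigma$. The law of $\tilde Z_{t-s}=Z(s,y;t,x)/p_{t-s}(x-y)$ depends only on $t-s$, and has mean one and finite variance [AJRS]. By [DT] and [CG] respectively,
$$\lim_{t\to\infty}\tfrac1t\log\mathbb E\tilde Z_t^q=\tfrac{\sigma^4}{24}(q^3-q)\quad(q>0),\qquad\liminf_{t\to\infty}\tfrac1t\,\mathbb E\log\tilde Z_t\ge-\tfrac{\sigma^4}{24}. \tag{3.3}$$

Fix $\theta,v_0>0$ with $\lambda+\theta^2/2<\theta v_0$. Then fix $q\in(0,1)$ so small that $\lambda+\theta^2/2+\sigma^4q^2/24<\theta v_0$. Define
$$N(w)=\int e^{q\theta y}[w](y)^q\,dy,\qquad R(u)=\frac{\log N(u)}{q\theta},\qquad R_t=R(u_t).$$
We think of $R(u)$ as the leading edge of $u$; it moves with translations of $u$. The functional $N$ is subadditive and comparable to its discretisation. We fix $C_N$ such that $\sum_{j\in\mathbb Z}e^{q\theta j}[w](j)^q\le C_NN(w)$. We have
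$$\int_y^\infty|w|\le Ce^{-\theta y}N(w)^{1/q},\qquad\mathbb EN(w_t)\le Ce^{Ct}N(w_0), \tag{3.4}$$
the latter by Lemma 3.1 and Jensen's inequality.

In the next two lemmas, $w_0$ is a bounded probability density on $[0,1]$, and all estimates are uniform in $w_0$. We let $\bar w$ solve (3.1) with coefficients $(\kappa,\sigma)$, driven by the white noise $\tilde\xi=\operatorname{sgn}(\beta)\xi$, where $\operatorname{sgn}0=1$.

**Lemma 3.2.** *As $T\to\infty$, $\mathbb EN(\bar w_T)=o(e^{q\theta v_0T})$.*

*Proof.* We may take $\tilde\xi=\xi$. Let $\mathcal H$ be generated by the noise in $[1,T-1]$, and put $Y=Z(-1,0;T+1,y)$. Since $P_1w_0\le Cp_2$ and $P_1\mathbf 1_{[y,y+1]}\le Cp_2(\cdot-y)$,
$$\mathbb E\big[[\bar w_T](y)\mid\mathcal H\big]\le Ce^{\kappa T}\,\mathbb E[Y\mid\mathcal H].$$
Minkowski's inequality gives $\mathbb E[Y^2\mid\mathcal H]\le C\,\mathbb E[Y\mid\mathcal H]^2$. Hence $\mathbb E[Y\mid\mathcal H]^q\le C\,\mathbb E[Y^q\mid\mathcal H]$ by the Paley–Zygmund inequality. Jensen's inequality now yields
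$$\mathbb E[\bar w_T](y)^q\le Ce^{q\kappa T}p_{T+2}(y)^q\,\mathbb E\tilde Z_{T+2}^q .$$
Integrate against $e^{q\theta y}$ and use (3.3). ∎

**Lemma 3.3.** *Fix $T$ and $\Lambda$. Suppose that $\alpha\le\kappa+\Lambda\chi$ and $\big||\beta|-\sigma\big|\le\Lambda\chi$ for a predictable field $\chi$ with values in $[0,1]$. As*
$$\mathcal I:=\mathbb E\int_0^T\!\!\int\chi w\,dx\,ds\to0,$$
*we have $\mathbb EN(w_T)\le\mathbb EN(\bar w_T)+o(1)$, uniformly in the coefficients. If also $\alpha\ge\kappa-\Lambda\chi$, then $\mathbb E\int(w_T-\bar w_T)^2\to0$.*

*Proof.* Let $e$ start from zero and solve
$$\partial_te=\tfrac12\Delta e+\kappa e+\sigma e\tilde\xi+(\alpha-\kappa)_+w+(|\beta|-\sigma)w\tilde\xi .$$
Then $\bar w+e-w$ solves the equation of $\bar w$ with source $(\kappa-\alpha)_+w\ge0$. Therefore $w\le\bar w+e$.

By Hölder's inequality and Lemma 3.1,
$$\mathbb E\int\chi^2w_s^2\le\Big(\mathbb E\int\chi w_s\Big)^{1/3}\Big(\mathbb E\int w_s^{5/2}\Big)^{2/3}\le Cs^{-1/2}\Big(\mathbb E\int\chi w_s\Big)^{1/3}.$$
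The Itô isometry and Gronwall's lemma then give
$$\mathbb E\int e_T^2\le C\int_0^T(T-s)^{-1/2}s^{-1/2}\Big(\mathbb E\int\chi w_s\Big)^{1/3}ds .$$
This tends to zero, since $\mathbb E\int\chi w_s$ is bounded and tends to zero in $L^1(ds)$. It controls the part of $N(w_T)$ coming from bounded $y$. The remaining part is small because $\mathbb Ew_T$ has Gaussian tails. For the last claim, apply the same estimate to $w-\bar w$ in place of $e$. ∎

From now on $\Lambda$ is a large constant depending only on $\mathfrak r$ and $\sigma$. By these lemmas we can fix $\tau\in\mathbb N$ and $\iota>0$ such that, for $T=\tau$, the bound $\mathcal I\le\iota$ implies $\mathbb EN(w_\tau)\le e^{q\theta v_0\tau}/(2C_N)$.

For general $w_0$, write $w=\sum_j[w_0](j)\,w^j$, where $w^j$ solves (3.1) from the normalised restriction of $w_0$ to $[j,j+1]$. Let $\mathcal I_j$ be the value of $\mathcal I$ for $w^j$. Subadditivity gives
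$$\mathbb EN(w_\tau)\le\tfrac12e^{q\theta v_0\tau}N(w_0)+C\sum_{j:\,\mathcal I_j>\iota}e^{q\theta j}[w_0](j)^q. \tag{3.5}$$

We say that $u$ has an *$L$-seed* at $y$ if $\int_{y-L}^{y+L}u\ge1/L$. A time $n\in\tau\mathbb N_0$ is a *seed time* if $u_n$ has an $L$-seed at $R_n$, with $L$ as in the next lemma. Let $S(a,b)$ be the number of seed times in $[a,b)$.

**Lemma 3.4.** *There is $L$ such that for every $v>v_0$, some $c>0$ and all $a<b$ in $\tau\mathbb N_0$, uniformly over $u_0$ with $0<N(u_0)<\infty$,*
$$\mathbb P\big(R_b-R_a\ge v(b-a),\ S(a,b)\le c(b-a)\big)\le e^{-c(b-a)}.$$

*Proof.* Let $R_0=0$, and apply (3.5) to $w=u$ with $\chi=u$. We have $P_su_0(x)\le Cs^{-1/2}e^{-\theta x}$ for $s\le\tau$, so Lemma 3.1 gives $\mathcal I_j\le Ce^{-\theta j}$. The sum in (3.5) thus runs over $j\le j_0$, for some fixed $j_0$.

If there is no $L$-seed at $0$ and $L$ is large, this sum is small, and $\mathbb EN(u_\tau)\le e^{q\theta v_0\tau}N(u_0)$. In general the same bound holds with an extra constant factor $C_1$. Hence $e^{q\theta(R_n-v_0n)}C_1^{-S(0,n)}$ is a supermartingale along $\tau\mathbb N_0$. Markov's inequality concludes the proof. ∎

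## 4 Invasion and coupling

### 4.1 Growth of islands

For $\mu\in(0,1]$, put
$$\phi_I=e^{-\mu\operatorname{dist}(\cdot,I)},\qquad V_I^\mu(u)=\langle1-u,\phi_I\rangle,\qquad V_I=V_I^1.$$
Since $P_t\phi_I\le e^{\mu^2t/2}\phi_I$, the process $e^{-Ct}V^\mu_I(u_t)$ is a supermartingale.

We say that $(\mathrm L_v)$ holds if there are $\mu,p\in(0,1]$, $T,\varepsilon_0>0$ and $\rho<1$ such that, for all $I$,
$$V_I^\mu(u_0)\le\varepsilon_0\quad\Longrightarrow\quad\mathbb E\,V^\mu_{I^{+vT}}(u_T)^p\le\rho\,V_I^\mu(u_0)^p.$$
Lemma 4.3 below shows that this is the case for $0<v<\mathfrak s$.

**Proposition 4.1.** *Assume $(\mathrm L_v)$. If $V_I(u_0)\le\varepsilon\le1$, there is a stopping time $\zeta$ with $\mathbb P(t\le\zeta<\infty)\le C\varepsilon^ce^{-ct}$ for all $t\ge0$, such that on $\{\zeta=\infty\}$,*
$$V_{I^{+vt}}(u_t)\le C\varepsilon^ce^{-ct}\qquad\text{for all }t\ge0.$$
*In particular $\mathfrak s\ge v$.*

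On $\{\zeta=\infty\}$ we say that *the cone over $I$ is filled*.

*Proof.* Splitting the integral at distance $\log(1/\varepsilon)$ from $I$ gives $V_I^\mu(u_0)\le\delta:=C\varepsilon^\mu$. We may assume $\sqrt\delta\le\varepsilon_0$, since otherwise we can take $\zeta=0$. Let $e^{apT}=\rho^{-1/2}$, and let $\zeta$ be the first time at which $V^\mu_{I^{+vt}}(u_t)>\sqrt\delta\,e^{-at}$. Iterating $(\mathrm L_v)$,
$$\mathbb E\big[V^\mu_{I^{+vnT}}(u_{nT})^p;\ \zeta\ge nT\big]\le\rho^n\delta^p .$$
The maximal inequality on $[nT,(n+1)T]$ gives $\mathbb P(nT\le\zeta<(n+1)T)\le C\delta^{p/2}\rho^{n/2}$, as required. For the last claim, take $I=(-\infty,-\sqrt t\,]$. ∎

The next lemma expresses the stability of the state $1$.

**Lemma 4.2.** *There are $\mu_0,b>0$ and $B\ge1$ with the following property. For every interval $J$ and $n\in\mathbb N$, with $U=V^{\mu_0}_{J^{+Bn}}(u_0)$, there is an event $\mathcal E$ such that*
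$$\mathbb P(\mathcal E^c)\le CU,\qquad\mathbb E\Big[\int_J(1-u_n);\ \mathcal E\Big]\le e^{-bn}U.$$

*Proof.* Let $w=1-u$, $b=\mathfrak r(1)/2$ and $\mu_0^2=b\wedge1$. The drift of $w$ is at most $-2bw+Cw^2$, so by Lemma 3.1,
$$\mathbb Ew_1\le e^{-2b}P_1w_0+C\int_0^1P_{1-s}\big[(P_sw_0)^2\big]\,ds .$$
Suppose $U_0:=V^{\mu_0}_{J^{+B}}(u_0)\le\varepsilon_0$. Let $w'$ and $w''$ be the parts of $w_0$ inside and outside $J^{+B}$. Then $(P_sw_0)^2\le C\varepsilon_0s^{-1/2}P_sw'+2P_sw''$, and $\langle w'',\phi_J\rangle\le e^{-\mu_0B}U_0$. For $\varepsilon_0$ small and $B$ large,
$$\mathbb EV_J^{\mu_0}(u_1)\le\big(e^{-3b/2}+C\varepsilon_0+Ce^{-\mu_0B}\big)U_0\le e^{-b}U_0 .$$
Hence $e^{bi}V^{\mu_0}_{J^{+B(n-i)}}(u_i)$, $0\le i\le n$, is a supermartingale until its second factor exceeds $\varepsilon_0$. Let $\mathcal E$ be the event that this does not happen. ∎

**Lemma 4.3.** *If $0<v<\mathfrak s$, then $(\mathrm L_v)$ holds. This is also true for $\sigma=0$.*

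*Proof.* Take $v'\in(v,\mathfrak s)$, and $\eta\in(0,1)$ such that $v'':=v'(1-\eta)-(B+1)\eta>v$. Take $\mu\le\mu_0/2$ with $\mu(v+2B)\le b\eta/4$. Let $T$ be a large integer, and suppose that $V:=V_I^\mu(u_0)=e^{-\mu\ell}$ with $\ell\ge T^2$.

We split $\langle1-u_T,\phi_I\rangle$ into three parts according to the distance from $I$. All limits are taken as $T\to\infty$, uniformly in $u_0$ and $I$.

*Distance above $\ell+v''T$.* This part is at most $2\mu^{-1}e^{-\mu v''T}V$.

*Distance below $\ell-2BT$.* Apply Lemma 4.2 with $n=T$ to each cell $[j,j+1]$ meeting this region, and call $U_j$ the corresponding value of $U$. Then $\sum_j\phi_I(j)U_j\le CTe^{\mu BT}V$. On these cells $\phi_I(j)\ge ce^{2\mu BT}V$, so $\sum_jU_j\to0$. With probability tending to one, all the events $\mathcal E$ occur and this part is at most $T^2e^{(\mu B-b)T}V$.

*The shells in between.* By symmetry we treat the right one, which is present if $\sup I<\infty$. Translate so that $\sup I=-\ell$; the shell is then $J=[-2BT,v''T]$. We have
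$$\int_{-\ell}^{-\eta T/2}(1-u_0)\le e^{-\mu\eta T/2}\to0.$$
By Lemma 3.1, setting $u_0=1$ to the left of $-\ell$ changes the solution at times up to $T$ by $o(1)$ in $L^1(\Omega\times[-4BT,\infty))$. Since $v'$ is an invasion speed, at time $T'=\lceil(1-\eta)T\rceil$,
$$\int_{-4BT}^{v'T'-\eta T/2}(1-u_{T'})\to0\quad\text{in probability.}$$
Now apply Lemma 4.2 at time $T'$ with $n=T-T'$. With probability tending to one, $\int_J(1-u_T)\le e^{-b\eta T/2}$. The shell then contributes at most $e^{(2\mu B-b\eta/2)T}V$.

Since $\phi_{I^{+vT}}\le e^{\mu vT}\phi_I$, the variable $Y=(V^\mu_{I^{+vT}}(u_T)/V)^{1/T}$ is at most $e^{-c}$ with probability tending to one. Also $\mathbb EY^T\le e^{CT}$, so $\mathbb EY^2\le C$. Thus $\mathbb EY\le e^{-c/2}$ for large $T$. This is $(\mathrm L_v)$ with $p=1/T$. ∎

### 4.2 Nucleation

Let $d(u,u')=\|u-u'\|_{L^1}+N(u-u')$. For deterministic $h\in L^2$, let $u^h$ be the solution driven by $\xi+h$. By the Cameron–Martin formula,
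$$\mathbb P(u_1^h\in A)\ge\tfrac12\quad\Longrightarrow\quad\mathbb P(u_1\in A)\ge\tfrac14e^{-\|h\|_{L^2}^2}. \tag{4.1}$$

**Lemma 4.4.** *For all $L,L',\eta>0$ there is $h$ such that*
$$\mathbb E\,d\big(u_1^h,\ u_1\vee\mathbf 1_{[-L',L']}\big)\le\eta$$
*whenever $u_0$ has an $L$-seed at $0$. In particular, $\mathbb P(V_{\{0\}}(u_1)\le\varepsilon)\ge p(L,\varepsilon)>0$ for all such $u_0$.*

*Proof.* Let $g\ge0$ be smooth and supported in $[-L',L']$, and take $h=(\sigma\delta)^{-1}g(x)\mathbf 1_{[1-\delta,1]}(t)$. On $[1-\delta,1]$, compare $u^h$ with the solution of $\partial_tU=\delta^{-1}gU(1-U)$ started from $u_{1-\delta}$. In the mild equation, the noise, the drift $f$ and, by (2.1), the heat flow contribute $o(1)$ as $\delta\to0$. Gronwall's lemma gives, in $L^2(\Omega)$ and uniformly in $x$ and $u_0$,
$$u_1^h(x)\to U^g(x):=\frac{u_1e^g}{1-u_1+u_1e^g}(x).$$
For $|x|\ge L'$ we have $\mathbb E|u_1^h-u_1|(x)\le C_ge^{-(|x|-L')^2/2}$. Therefore $\mathbb E\,d(u_1^h,U^g)\to0$.

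For $|x|\le L'$, Lemma 3.1 gives
$$\mathbb E[1-U^g(x)]\le e^{-g(x)}\,\mathbb E[1/u_1(x)]\le C_{L,L'}e^{-g(x)}.$$
It remains to choose $g$ large on most of $[-L',L']$, and then $\delta$ small. The last claim follows from (4.1). ∎

### 4.3 Coupling

**Proposition 4.5.** *Let $0<v<\mathfrak s$ and $T\in(0,\infty]$. Suppose that*
$$\Gamma(u_0,0)+\Gamma(u_0',0)\le\varepsilon,\qquad N(u_0-u_0')\sum_{0\le n\le T/\tau}e^{q\theta(v_0-v)n\tau}\le\varepsilon .$$
*Then the two solutions can be coupled so that, with constants independent of $T$,*
$$\mathbb P\Big(\sup_{t\le T}\|u_t-u_t'\|_{L^1}>\varepsilon^c\Big)\le C\varepsilon^c.$$

*Proof.* In this proof, $u$ and $u'$ are driven by the same noise and solve a modified system. With $D=u'-u$, we add the drift $KDu(1-u)$ to the equation for $u$, and the drift $-KDu'(1-u')$ to the equation for $u'$. This system has Lipschitz coefficients and preserves $[0,1]^2$.

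*Step 1: One block.* Let $\gamma=u(1-u)+u'(1-u')$. Then $D$ solves the linear equation with coefficients
$$\alpha=\frac{f(u')-f(u)}{u'-u}-K\gamma,\qquad\beta=\sigma(1-u-u').$$
The hypotheses of Lemma 3.3 hold with $\chi=\min(u+u',\,2-u-u')$ and with $\Lambda$ independent of $K$. Moreover,
$$\chi\le(u+u')(2-u-u')=2\gamma+D^2 .$$

Decompose the solution started from $|D_0|$ as in (3.5). Since
$$0\le\mathbb E\int w^j_\tau=1+\mathbb E\int_0^\tau\!\!\int\alpha w^j,$$
we have $\mathbb E\iint\gamma w^j\le C/K$. Point 1 of Lemma 3.1 is uniform in $K$, and gives $\|D_s(x)\|_2\le Cs^{-1/2}\|D_0\|_{L^1}$. Hence
$$\mathcal I_j\le C/K+C\|D_0\|_{L^1}\qquad\text{for all }j.$$
Fix $K$ large and $\eta_0$ small. By (3.5),
$$\|D_0\|_{L^1}\le\eta_0\quad\Longrightarrow\quad\mathbb EN(D_\tau)\le e^{q\theta v_0\tau}N(D_0). \tag{4.2}$$

*Step 2: The cost of the drifts.* For $\eta\le\eta_0$, let $n^*$ be the first $n$ with $\sum_{i\le n}\|D_{i\tau}\|_{L^1}>\eta$. We switch off the additional drifts at time $n^*\tau$. Since $e^{-Ct}\|D_t\|_{L^1}$ is a supermartingale and $|D|\le1$,
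$$\mathbb E\int_0^{n^*\tau}\!\!\int D^2\le C\eta,\qquad\mathbb P\Big(\sup_{t<n^*\tau}\|D_t\|_{L^1}>\sqrt\eta\Big)\le C\sqrt\eta . \tag{4.3}$$
The additional drifts amount to shifting $\xi$ by $\pm KD/\sigma$. By Girsanov's theorem and Pinsker's inequality, the laws of $u$ and of $u'$ are within total variation distance $C\sqrt\eta$ of the laws of true solutions of (1.1).

*Step 3: The drifts stay on.* Define $a$ by $e^{q\theta a}=\varepsilon^{-1/4}$, and set $y_n=vn\tau-a$. By (3.4),
$$\|D_{n\tau}\|_{L^1}\le\Gamma(u_{n\tau},y_n)+\Gamma(u'_{n\tau},y_n)+C\big(e^{-q\theta y_n}N(D_{n\tau})\big)^{1/q}.$$
Apply Proposition 4.1 with $I=(-\infty,-a]$, together with Step 2. For some $c_0\in(0,\frac14]$, the first two terms have sum over $n$ at most $C\varepsilon^{c_0}$, outside an event of probability $C\varepsilon^{c_0}+C\sqrt\eta$. For the third term, (4.2) gives
$$\mathbb E\sum_{n\le n^*\wedge T/\tau}e^{-q\theta y_n}N(D_{n\tau})\le\varepsilon^{3/4}.$$

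Take $\eta=\varepsilon^{c_0/2}$ and $\varepsilon$ small. With probability at least $1-C\varepsilon^c$, we obtain $\sum_{n\le n^*\wedge T/\tau}\|D_{n\tau}\|_{L^1}<\eta$, which forces $n^*\tau>T$. We conclude with (4.3), coupling each of $u,u'$ maximally to a true solution. ∎

## 5 Wave speed

In Sections 5.1 and 5.2 we assume $\mathfrak s>0$.

### 5.1 Lower bound on the wave speed

Both bounds use the fact that recurrent seeds along a line fill the region behind it.

**Lemma 5.1.** *Let $v>0$, and let $u_0$ depend on $t$. Suppose that for all $0<a<b<1$ and $\eta>0$ there is $L$ with the following property. For every $k$ and all large $t$, with probability at least $1-\eta$, there are at least $k$ integers $n\in[at,bt]$ such that $u_n$ has an $L$-seed at a point of $[avt,bvt]$. Then, for all $0<a<b<1$,*
$$\int_{avt}^{bvt}(1-u_t)\to0\quad\text{in probability.}$$

*Proof.* Subdividing $[a,b]$, we may assume $(b-a)v<(1-b)\mathfrak s/2$. By Lemma 4.4, a seed at $y$ at time $n$ gives $V_{\{y\}}(u_{n+1})\le\varepsilon$ with conditional probability at least $p(L,\varepsilon)$. At the first success, apply Proposition 4.1 with speed $\mathfrak s/2$.

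With probability at least $1-\eta-(1-p(L,\varepsilon))^k-C\varepsilon^c$, we obtain a filled cone that contains $[avt,bvt]$ at time $t$. Let $t\to\infty$, then $k\to\infty$, and then $\varepsilon,\eta\to0$. ∎

**Proposition 5.2.** *We have $\mathfrak s\ge\mathfrak s_{\rm lin}$.*

*Proof.* Let $0<v<\mathfrak s_{\rm lin}$. By Jensen's inequality and (3.3), in the notation of Lemma 3.2,
$$\mathbb E\log[\bar w_T](vT)\ge(\lambda-v^2/2)T-o(T).$$
Fix $T\in\mathbb N$ for which this is at least $2$.

Let $A=[u_0](0)>0$, and let $\underline u\le u$ be the solution started from $u_0\mathbf 1_{[0,1]}$. Lemma 3.3 applies to $w=\underline u/A$, with $\chi=\underline u$ and $\mathcal I\le CA$. By Lemma 3.1, the variable $Y=[w_T](vT)$ has uniformly bounded positive and negative moments. Thus $\mathbb E\log Y\ge1$ when $A$ is small, and then $\mathbb EY^{-p}\le\rho<1$ for some small $p>0$.

Consequently, $A_n=[u_{nT}](vnT-1)$ satisfies $\mathbb EA_{n+1}^{-p}\le\rho\,\mathbb EA_n^{-p}+C$. If $\Gamma(u_0,0)\le\frac12$, this gives $\mathbb P(A_n<1/L)\le CL^{-p}$ for all $n$. By Markov's inequality, the hypothesis of Lemma 5.1 holds. Together with $\mathfrak s>0$, the lemma shows that every positive $v'<v$ is an invasion speed. ∎

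### 5.2 Upper bound on the wave speed

**Proposition 5.3.** *If $u_0$ is steep and $v>\mathfrak s$, then $\int_{vt}^\infty u_t\to0$ in probability.*

*Proof.* Since $\lambda\le\mathfrak s^2/2$, we can choose $\theta<\mathfrak s$ and $v_0\in(\mathfrak s,v)$ in Section 3.2. Steep profiles then have $N(u_0)<\infty$.

*Step 1: The fastest edge.* Let $\bar R(t)=\sup\mathbb E[R_t-R_0]$, the supremum being over all profiles with $0<N(u_0)<\infty$. This function is subadditive, so $\bar R(t)/t$ tends to $\mathfrak s^*:=\inf_t\bar R(t)/t$.

Increments of $R$ over bounded times are bounded in $L^2$, uniformly in the initial profile. For the upper tail this follows from (3.4). For the lower tail, Lemma 3.1 and Jensen's inequality give $\mathbb E[N(u_0)/N(u_t)]\le C$. Splitting time into long blocks and using the orthogonality of martingale increments, we find
$$\sup_{u_0}\mathbb E(R_t-R_0-\mathfrak s^*t)_+=o(t). \tag{5.1}$$
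By (3.4), it suffices to show that $\mathfrak s^*\le v_0$. Suppose that $\mathfrak s^*>v_0$.

*Step 2: A fast edge leaves a filled region.* For each $t$, choose a profile $u_0^*$ with $R_0=0$ and $\mathbb ER_t\ge\mathfrak s^*t-1$. Applying (5.1) on $[0,s]$ and on $[s,t]$ gives
$$\sup_{s\le t}\mathbb E|R_s-\mathfrak s^*s|=o(t).$$
By Lemma 3.4, with probability tending to one, a given window $[at,bt]$ contains at least $ct$ seed times. At all but $o(t)$ of them, $R_n=\mathfrak s^*n+o(t)$. Lemma 5.1 therefore gives, for all $0<a<b<1$,
$$\int_{a\mathfrak s^*t}^{b\mathfrak s^*t}(1-u_t^*)\to0\quad\text{in probability.}$$

*Step 3: Transfer to other initial data.* Choose $v_1\in(0,\mathfrak s)$ and $\eta$ with $v_0-v_1<\eta<\mathfrak s^*-\mathfrak s$. Let $u_0$ be any family with $\Gamma(u_0,0)\to0$, and put $u_0'=u_0\vee u_0^*(\cdot+\eta t)$. Then $N(u_0'-u_0)\le e^{-q\theta\eta t}$. Proposition 4.5 applies with speed $v_1$, horizon $t$ and $\varepsilon\to0$.

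By comparison and Step 2,
$$\int_0^{(b\mathfrak s^*-\eta)t}(1-u_t)\to0\quad\text{in probability.}$$
Also $\Gamma(u_t,0)\to0$. So $b\mathfrak s^*-\eta$ is an invasion speed, and it exceeds $\mathfrak s$ for $b$ close to $1$. This is a contradiction. ∎

### 5.3 The two regimes

**Lemma 5.4.** *If $r:=\min\mathfrak r>0$, then $\mathfrak s>0$. If $\mathfrak r\equiv r\le1$ and $\sigma=1$, then $\mathfrak s\ge cr$ for a universal $c>0$.*

*Proof.* Let $\omega_s=P_s(1-u_0)$. Apply point 2 of Lemma 3.1 to $u$ and to $1-u$. For a small fixed $T$ and all $s\le T$, this gives
$$\mathbb E\,u_s(1-u_s)\ge\tfrac12\,\omega_s(1-\omega_s).$$

For $s\in[T/2,T]$, the function $\omega_s$ has a bounded Lipschitz constant. If $V=V_I^\mu(u_0)$ is small, then $\omega_s<\frac12$ on $I$. Let $x_\pm$ be the nearest points on either side of $I$ where $\omega_s=\frac12$, or $\pm\infty$ if there are none. Between them, $\omega_s\le2\omega_s(1-\omega_s)$. Beyond a finite $x_\pm$, the integral of $\phi_I$ equals $\phi_I(x_\pm)/\mu$. This is at most $C\mu^{-1}\langle\omega_s(1-\omega_s),\phi_I\rangle$, by the Lipschitz bound.

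Hence $\langle\omega_s(1-\omega_s),\phi_I\rangle\ge c\mu V$, with $c$ independent of $\mu$. The mild equation gives
$$\mathbb EV^\mu_{I^{+vT}}(u_T)\le e^{\mu vT}\big(e^{\mu^2T/2}-cr\mu\big)V .$$
Taking $\mu=v=c'r$ with $c'$ small proves $(\mathrm L_v)$. Proposition 4.1 concludes the proof. ∎

**Lemma 5.5.** *In the setting of point 2 of Theorem 2.5, let $\mathfrak s_0>\sqrt{2\kappa}$ be the deterministic wave speed. Then $\liminf_{\sigma\to0}\mathfrak s\ge\mathfrak s_0$.*

*Proof.* First let $\sigma=0$ and $0<v<v'<\mathfrak s_0$. If $\Gamma(u_0,0)$ is small, then $u_1$ is close to $1$ on a fixed half-line. By the spreading theorem of [AW], $u_t\to1$ uniformly on $(-\infty,v't]$. From a fixed time on, $w=1-u$ therefore satisfies
$$\partial_tw\le\tfrac12\Delta w-bw+C\mathbf 1_{\{x>v't\}},\qquad b=\mathfrak r(1)/2.$$
Testing against $e^{-\mu(x-vt)_+}$, with $\mu$ small, shows that $v$ is an invasion speed.

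By Lemma 4.3, $(\mathrm L_v)$ holds for $\sigma=0$ and every $v\in(0,\mathfrak s_0)$. Being deterministic, it holds with $p=1$. The Gronwall argument of Lemma 3.1 gives $\|u_T^\sigma(x)-u_T^0(x)\|_2\le C\sigma P_T(1-u_0)(x)$. So $(\mathrm L_v)$ persists for small $\sigma$. ∎

Since the noise takes both signs, there is no pathwise comparison between (1.1) and its linearisation. For weak noise we prove one in the mean.

**Proposition 5.6.** *If $\mathfrak r\equiv1$ and $\sigma$ is small enough, then $\mathfrak s=\mathfrak s_{\rm lin}$.*

*Proof.* Let $\sigma\le1$, and let $u$ and the solution $\bar u$ of $\partial_t\bar u=\frac12\Delta\bar u+\bar u(1+\sigma\xi)$ both start from $H$. Fix $v>\mathfrak s_{\rm lin}$ and $t\ge2$, and put
$$\nu=\mathbf 1_{[vt,vt+1]},\qquad Y_s(y)=e^{t-s}\int Z(s,y;t,x)\nu(x)\,dx,\qquad\Phi(s)=\mathbb E\frac{\langle u_s,Y_s\rangle}{\langle\bar u_t,\nu\rangle}.$$
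The function $Y$ solves the linear equation backwards in time [AJRS], and $\langle\bar u_s,Y_s\rangle=\langle\bar u_t,\nu\rangle$. Conditioning on $Y_1$, Lemma 3.1 gives $\Phi(1)\le C$. We claim that $\Phi$ is non-increasing on $[1,t-1]$.

*Step 1: Itô's formula.* Let $[s,s+h]\subset[1,t-1]$ with $h\le\frac12$. For $s'\in[s,s+h]$, let $D_{s'}$ be the linear solution started from $u_s$ at time $s$, minus $u_{s'}$. Then
$$\partial_{s'}D=\tfrac12\Delta D+(D+u^2)(1+\sigma\xi),\qquad\|D_{s'}(y)\|_p\le Ch^{1/4}.$$
Put $\psi_{s'}=e^{s+h-s'}P_{s+h-s'}Y_{s+h}$ and $M_{s'}=\langle\bar u_{s'},\psi_{s'}\rangle$. Conditionally on $Y_{s+h}$, the process $M$ is a martingale. Itô's formula for $\langle D,\psi\rangle/M$ gives
$$\Phi(s)-\Phi(s+h)=\int_s^{s+h}\!\!\int\mathbb E\Big[\frac{u^2\psi}{M}-\sigma^2\frac{u^2\bar u\psi^2}{M^2}\Big]dy\,ds'+O_t(h^{5/4}).$$
The error collects the terms containing a factor $D$. They are bounded by Hölder's inequality and Lemma 3.1.

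*Step 2: The integrand is non-negative.* Let $\mathbb E'$ denote expectation conditional on the noise outside $(s-1,s+1)$. Set
$$U=P_{s'-s+1}u_{s-1},\qquad\bar U=P_{s'-s+1}\bar u_{s-1},\qquad\Psi=P_{s+1-s'}Y_{s+1},\qquad\bar M=\langle\bar U,\Psi\rangle.$$
Apply Lemma 3.1 forwards from time $s-1$ and backwards from time $s+1$. The ratios $u/U$, $\bar u/\bar U$, $\psi/\Psi$ and $M/\bar M$ have all positive and negative $\mathbb E'$-moments bounded by universal constants. By (3.2), $\bar U\Psi\le2\bar M$. Therefore
$$\mathbb E'\frac{u^2\psi}M\ge c\,\frac{U^2\Psi}{\bar M},\qquad\mathbb E'\frac{u^2\bar u\psi^2}{M^2}\le C\,\frac{U^2\Psi}{\bar M}.$$
For $\sigma^2\le c/C$ we obtain $\Phi(s+h)\le\Phi(s)+O_t(h^{5/4})$. Summing and letting $h\to0$ proves the claim.

*Step 3: Conclusion.* Lemma 3.2, with $\theta=\mathfrak s_{\rm lin}$ and $v_0\in(\mathfrak s_{\rm lin},v)$, shows that $\langle\bar u_t,\nu\rangle\to0$ in probability. Since $\Phi(t-1)\le C$, also $\langle u_{t-1},Y_{t-1}\rangle\to0$. Lemma 3.1 then gives $\langle u_t,\nu\rangle\to0$, so $v\ge\mathfrak s$. Thus $\mathfrak s\le\mathfrak s_{\rm lin}$. The reverse inequality follows from Lemma 5.4 and Proposition 5.2. ∎

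## 6 Pushed fronts

We now assume $\mathfrak s>\mathfrak s_{\rm lin}$. For every $\theta$ close enough to $\mathfrak s$, we can choose $v_0<\mathfrak s$ in Section 3.2. We do so and fix $v\in(v_0,\mathfrak s)$. Unless stated otherwise we take $\theta<\mathfrak s$, so that steep profiles have finite $N$. Proposition 4.5 is now available with $T=\infty$.

### 6.1 Width of the front

**Proposition 6.1.** *There is $c_*>0$ such that the sets $\mathcal G_k=\{u:\Gamma(u,R(u)-k)\le e^{-c_*k}\}$ satisfy the following.*

1. *If $\Gamma(u_0,0)+N(u_0)<\infty$, then $\lim_{k\to\infty}\limsup_{t\to\infty}\mathbb P(u_t\notin\mathcal G_k)=0$.*
2. *If $u_0=H$, then $\mathbb P(u_t\notin\mathcal G_k)\le Ce^{-ck}$ for all $t,k\ge0$.*

*Proof.* All cones in this proof have speed $v$. Fix a small $\varepsilon>0$, and translate $u_0$ so that $V_{(-\infty,0]}(u_0)\le\varepsilon$. Let $G$ be the event that the cone over $(-\infty,0]$ is filled.

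*Step 1: Attempts.* At each seed time $n>0$ we make an attempt. It succeeds if $V_{\{R_n\}}(u_{n+1})\le\varepsilon$ and the cone over $\{R_n\}$, started at time $n+1$, is filled. We then call $n$ a *source*. On $G$ we also count $0$ as a source.

By Lemma 4.4 and Proposition 4.1, an attempt succeeds with conditional probability bounded below. A failure is detected at a stopping time, after a delay $\Delta\ge1$ with uniformly exponential tails. So, for small $c>0$,
$$\mathbb E[e^{c\Delta};\text{ failure}\mid\mathcal F_n]\le\rho<1 .$$
Starting from a fixed time $n$, follow one attempt at a time, moving to the next seed time after each failure. The total duration of the failed attempts, up to the first success, has a bounded exponential moment. If $(n,b]$ contains no source, these attempts cover all its seed times. Hence
$$\mathbb P\big(S(n,b)\ge j,\ \text{no source in }(n,b]\big)\le Ce^{-cj}. \tag{6.1}$$

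*Step 2: Sources are frequent.* Let $a<b$ in $\tau\mathbb N_0$, with $b-a\ge C(1+|R_0|)$. Suppose that $G$ occurs and that $(a,b]$ contains no source. Let $n\le a$ be the last source before $b$. Its cone is filled, so
$$R_b-R_n\ge v(b-n)-C-|R_0|\ge\tfrac12(v+v_0)(b-n).$$
Apply Lemma 3.4 and (6.1), and sum over $n\le a$. This gives
$$\mathbb P\big(G,\ \text{no source in }(a,b]\big)\le Ce^{-c(b-a)}. \tag{6.2}$$

*Step 3: The cones overlap.* Fix a small $\delta>0$, and let $C_\delta(1+|R_0|)\le k\le t$. We use (6.2), (3.4) and a union bound. On $G$, outside an event of probability $Ce^{-ck}$, the following hold:

- every interval $(a,b]\subset[0,t]$ with endpoints in $\tau\mathbb N_0$ and $b-a\ge\delta(k+t-b)$ contains a source;
- $R_b-R_a\le C_2(b-a)+\delta(k+t-a)$ for all $a<b\le t$ in $\tau\mathbb N_0\cup\{t\}$, where $C_2$ does not depend on $\delta$.

Let $0=n_0<\dots<n_J$ be the sources up to time $t-k$. Then $n_{i+1}-n_i\le3\delta(t-n_i)$ and $t-n_J\le2k$. For $\delta$ small, it follows that
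$$R_{n_{i+1}}-R_{n_i}\le\tfrac12v(t-n_i),\qquad R_t-R_{n_J}\le C_3k .$$
Thus $R_{n_{i+1}}$ lies to the left of the right end of the $i$-th cone at time $t$. By induction, these cones cover $(-\infty,R_t-C_3k]$ at time $t$. Therefore
$$\Gamma(u_t,R_t-C_3k)\le C\sum_ie^{-c(t-n_i)}\le Ce^{-ck}. \tag{6.3}$$

Point 1 follows, since translating $u_0$ further makes $\mathbb P(G)$ arbitrarily close to $1$. For point 2, take $u_0=H_{\delta'k}$ with $\delta'$ small, so that $\mathbb P(G^c)\le Ce^{-ck}$. In the remaining case $t<k$, the bound (6.3) holds with probability at least $1-Ce^{-ck}$ after enlarging $C_3$, by (3.4) and $\mathbb E(1-u_t)\le e^{Ct}P_t(1-u_0)$. ∎

We call $u$ *$\varepsilon$-sharp at $y$* if $d(u(\cdot+y),H)\le\varepsilon$. By Proposition 4.5, two solutions started from profiles that are $\varepsilon$-sharp at the same point can be coupled so that
$$\mathbb P\Big(\sup_{t\ge0}\|u_t-u_t'\|_{L^1}>C\varepsilon^c\Big)\le C\varepsilon^c. \tag{6.4}$$

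**Lemma 6.2.** *Let $\varepsilon>0$. For all large $k$, and then all large $L'$, there is $p>0$ with the following property. If $u_0\in\mathcal G_k$, then $u_1$ is $\varepsilon$-sharp at $R_0+L'$ with probability at least $p$.*

*Proof.* Let $R_0=0$. Then $u_0$ has a $(k+2)$-seed at $0$. By Lemma 3.1 and (3.4), as $L'\to\infty$,
$$\mathbb E\,\Gamma(u_1,-L')\le Ce^{-c_*k}+o(1),\qquad e^{-q\theta L'}\,\mathbb EN(u_1)\to0.$$
So $u_1\vee\mathbf 1_{[-L',L']}$ is $\varepsilon/2$-sharp at $L'$ with probability at least $3/4$. Apply Lemma 4.4 and (4.1). ∎

### 6.2 The travelling wave

**Proposition 6.3.** *Points 1 and 2 of Theorem 2.4 hold.*

*Proof.* *Step 1: Existence.* The centred profiles with $u-H\in L^1$ form a Polish space for the $L^1$ distance. The process $\hat u_t$ is Feller on this space, since $\mathbb E\|u_t-u_t'\|_{L^1}\le e^{Ct}\|u_0-u_0'\|_{L^1}$.

Let $u_0=H$. For $u\in\mathcal G_k$, (3.4) gives
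$$|m(u)-R(u)|\le k+C,\qquad\int u(1-u)\le k+C. \tag{6.5}$$
By Proposition 6.1, $\hat u_t$ therefore satisfies the tail bound of point 2, uniformly in $t$. Applying (2.1) conditionally on $\mathcal F_{t-1}$ gives local equicontinuity in probability. So the laws of $\hat u_t$, $t\ge1$, are tight. The Krylov–Bogoliubov theorem gives an invariant law $\pi$, which inherits the tail bound.

Now apply Proposition 6.1 with some $\theta>\mathfrak s$. The corresponding variables $N(\hat u_t)$ are tight, and $N$ is lower semicontinuous. Hence $\pi$ is carried by steep profiles.

*Step 2: Convergence.* Run two independent solutions from steep data, and fix $\varepsilon>0$. By Proposition 6.1, the probability that both lie in $\mathcal G_k$ at infinitely many integer times tends to one as $k\to\infty$. By Lemma 6.2 and the conditional Borel–Cantelli lemma, they are almost surely both $\varepsilon$-sharp at some common time. From the first such time, translate one of them and continue with the coupling (6.4).

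On centred profiles, the distance $\inf_y\|u-u'(\cdot+y)\|_{L^1}$ induces the $L^1$ topology. Since $\varepsilon$ is arbitrary,
$$\mathbb EF(\hat u_t)-\mathbb EF(\hat u_t')\to0$$
for every bounded $F$ that is Lipschitz for this distance. Integrating over $u_0'$ with law $\pi$ proves convergence to $\pi$, and hence uniqueness.

*Step 3: The speed.* For $u_0=H$ we have $\mathbb E\,m(u_t)=\int_0^t\mathbb E\int f(u_s)\,dx\,ds$. By (6.5), all moments of $\int|f(u_s)|$ are bounded uniformly in $s$. Dividing by $t$ and using Theorem 2.3 gives $\mathfrak s=\mathbb E\int f(U)$. ∎

### 6.3 Fluctuations

**Proposition 6.4.** *Point 3 of Theorem 2.4 holds.*

*Proof.* As shown above, a solution with steep data becomes $\varepsilon$-sharp in finite time. By (6.4), it suffices to treat $u_0=H$.

Write $X_t=m(u_t)$, and let $F_t$ be its distribution function. The process $X$ has drift $\int f(u_t)$ and bracket density $\sigma^2\int u_t^2(1-u_t)^2$. So (6.5) and Proposition 6.1 give
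$$\|X_{s+t}-X_s\|_p\le C_p(t+\sqrt t). \tag{6.6}$$

*Step 1: Approximate additivity.* Suppose that $u_s\in\mathcal G_k$. Then $u_s$ lies between $u_s\wedge H_{R_s-k}$ and $u_s\vee H_{R_s+k}$. These profiles are $Ce^{-ck}$-sharp at $R_s-k$ and $R_s+k$ respectively.

Let $G$ be the conditional distribution function of $X_{s+t}-X_s$ given $\mathcal F_s$. By comparison, (6.4) and (6.5), for large $k$,
$$F_t(x-3k)-Ce^{-ck}\le G(x)\le F_t(x+3k)+Ce^{-ck}\qquad\text{for all }x. \tag{6.7}$$
This holds outside an event of probability $Ce^{-ck}$, with constants independent of $s$ and $t$.

The conditional quantile coupling produces a copy $X'$ of $X_t$ that is independent of $\mathcal F_s$. Put $E=X_{s+t}-X_s-X'$. By (6.6) and (6.7),
$$\mathbb E(E-3k)_+=\int\mathbb E\big(F_t(x-3k)-G(x)\big)_+dx\le C(1+t)e^{-ck},$$
and the same holds for $-E$. Interpolate with the $L^8$ bound in (6.6), and take $k=C\log(2+t)$. We obtain
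$$\|X_{s+t}-X_s-X'\|_4\le C\log(2+t). \tag{6.8}$$
Applied to consecutive intervals of length $t$, this construction gives independent copies of $X_t$.

*Step 2: The invariance principle.* Let $\gamma(t)=(\operatorname{Var}X_t/t)^{1/2}$. Taking $s=t\ge1$ in (6.8) gives
$$|\mathbb EX_{2t}-2\,\mathbb EX_t|\le C\log(2+t),\qquad|\gamma(2t)-\gamma(t)|\le Ct^{-1/2}\log(2+t). \tag{6.9}$$
Summing over dyadic scales, we find that $|\mathbb EX_t-\mathfrak st|\le C\log(2+t)$, that $\gamma$ is bounded, and that $\gamma(2^n)^2$ converges to some $\mathfrak d\ge0$.

The same estimate (6.8) yields
$$\|X_{2t}-\mathbb EX_{2t}\|_4\le2^{1/4}\|X_t-\mathbb EX_t\|_4+C\sqrt t .$$
Iterating this, and using (6.6) for short times, we get
$$\|X_{s+t}-X_s-\mathfrak st\|_4\le C\sqrt t\qquad\text{for all }s,t\ge0.$$
The rescaled processes are therefore tight.

Now split time into blocks whose length is a power of $2$ of order $T^{3/4}$. On a time interval of order $T$, the errors in (6.8) add up to $O(T^{1/4}\log T)$. Lyapunov's central limit theorem identifies the limit as a Brownian motion of variance $\mathfrak d$. By uniform integrability, $\gamma(t)^2\to\mathfrak d$.

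*Step 3: If $\mathfrak d=0$, the front is concentrated.* Suppose that $\mathfrak d=0$. Then (6.9) gives $\operatorname{Var}X_t\le C\log^2(2+t)$.

Let $Q(X,\ell)=\sup_x\mathbb P(x\le X\le x+\ell)$, and let $\Sigma_j$ be a sum of $j$ independent copies of $X_t$. The Kolmogorov–Rogozin inequality [Rog] states that
$$Q(\Sigma_j,\ell)\le C\big(j(1-Q(X_t,\ell))\big)^{-1/2}.$$
Iterating (6.7), for $\ell\ge\ell_0:=6jk+1$ we also have
$$Q(X_{jt},2\ell)\le3\,Q(\Sigma_j,\ell)+Cje^{-ck}.$$
Fix $j$ and then $k$ large. For $\ell\ge\ell_0$, the bound $Q(X_t,\ell)\le0.9$ then implies $Q(X_{jt},2\ell)\le0.9$. Iterating would give $\operatorname{Var}X_{j^nt}\ge c\,4^n$, which is impossible.

Hence the medians $a_t$ of $X_t$ satisfy
$$\mathbb P(|X_t-a_t|\le\ell_0)>0.9\qquad\text{for all }t.$$
Together with (6.7), this gives $a_{s+t}\le a_s+a_t+C$.

*Step 4: Contradiction.* Take $\varepsilon$ small and $k$ large. With probability at least $0.8$, there are infinitely many integers $n$ with $X_n\ge a_n-\ell_0$ and $u_n\in\mathcal G_k$. By Lemma 6.2, for any large $L'$ there is a stopping time $n$, finite with probability at least $0.8$, at which $u_n$ is $\varepsilon$-sharp at a point beyond $a_n+L'/2$.

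By (6.4), for large $t$, with probability more than $1/2$ we have $n\le t$ and
$$X_t\ge a_n+L'/2+a_{t-n}-\ell_0-1\ge a_t+L'/2-C .$$
For $L'$ large this contradicts the definition of $a_t$. Therefore $\mathfrak d>0$. ∎

## References

[ACRS] J. Armero, J. Casademunt, L. Ramírez-Piscina and J. M. Sancho. Ballistic and diffusive corrections to front propagation in the presence of multiplicative noise. *Phys. Rev. E* 58, 1998.

[AJRS] T. Alberts, C. Janjigian, F. Rassoul-Agha and T. Seppäläinen. The Green's function of the parabolic Anderson model and the continuum directed polymer. arXiv:2208.11255.

[AW] D. G. Aronson and H. F. Weinberger. Multidimensional nonlinear diffusion arising in population genetics. *Adv. Math.* 30, 1978.

[BEK] N. Biswas, A. Etheridge and A. Klimek. The spatial Lambda-Fleming-Viot process with fluctuating selection. *Electron. J. Probab.* 26, 2021.

[CG] I. Corwin and P. Ghosal. Lower tail of the KPZ equation. *Duke Math. J.* 169, 2020.

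[CV] F. Comets and V. Vargas. Majorizing multiplicative cascades for directed polymers in random media. *ALEA* 2, 2006.

[DT] S. Das and L.-C. Tsai. Fractional moments of the stochastic heat equation. *Ann. Inst. Henri Poincaré Probab. Stat.* 57, 2021.

[EFHP] A. Etheridge, R. Forien, T. Hughes and S. Penington. Fluctuations for fully pushed stochastic fronts. arXiv:2604.00128.

[FM] P. C. Fife and J. B. McLeod. The approach of solutions of nonlinear diffusion equations to travelling front solutions. *Arch. Ration. Mech. Anal.* 65, 1977.

[HH1] C. H. S. Hamster and H. J. Hupkes. Travelling waves for reaction–diffusion equations forced by translation invariant noise. *Physica D* 401, 2020.

[HH2] C. H. S. Hamster and H. J. Hupkes. Stability of traveling waves on exponentially long timescales in stochastic reaction-diffusion equations. *SIAM J. Appl. Dyn. Syst.* 19, 2020.

[HMS] M. Hairer, J. C. Mattingly and M. Scheutzow. Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. *Probab. Theory Related Fields* 149, 2011.

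[Kuc] T. Kuczek. The central limit theorem for the right edge of supercritical oriented percolation. *Ann. Probab.* 17, 1989.

[Kue] C. Kuehn. Travelling waves in monostable and bistable stochastic partial differential equations. *Jahresber. Dtsch. Math.-Ver.* 122, 2020.

[LWH] Y. Li, H. Wen and J. Huang. Feynman-Kac representation and the asymptotic speed of the Fisher-KPP equation with finite-activity jump noise. arXiv:2611.07868.

[MM] B. Mallein and P. Miłoś. Maximal displacement of a supercritical branching random walk in a time-inhomogeneous random environment. *Stochastic Process. Appl.* 129, 2019.

[MMQ] C. Mueller, L. Mytnik and J. Quastel. Effect of noise on front propagation in reaction-diffusion equations of KPP type. *Invent. Math.* 184, 2011.

[MMR] C. Mueller, L. Mytnik and L. Ryzhik. The speed of a random front for stochastic reaction–diffusion equations with strong noise. *Comm. Math. Phys.* 384, 2021.

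[MS] C. Mueller and R. B. Sowers. Random travelling waves for the KPP equation with noise. *J. Funct. Anal.* 128, 1995.

[Mue] C. Mueller. On the support of solutions to the heat equation with noise. *Stochastics Stochastics Rep.* 37, 1991.

[Nol] J. Nolen. An invariance principle for random traveling waves in one dimension. *SIAM J. Math. Anal.* 43, 2011.

[Rog] B. A. Rogozin. An estimate for concentration functions. *Theory Probab. Appl.* 6, 1961.

[Rot] F. Rothe. Convergence to pushed fronts. *Rocky Mountain J. Math.* 11, 1981.

[RRC] A. Rocco, L. Ramírez-Piscina and J. Casademunt. Kinematic reduction of reaction-diffusion fronts with multiplicative noise: derivation of stochastic sharp-interface equations. *Phys. Rev. E* 65, 2002.

[RT] T. Rosati and A. Tóbiás. The wave speed of an FKPP equation with jumps via coordinated branching. arXiv:2201.08196.

[Shi] T. Shiga. Two contrasting properties of solutions for one-dimensional stochastic partial differential equations. *Canad. J. Math.* 46, 1994.

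[TRCS] G. Tripathy, A. Rocco, J. Casademunt and W. van Saarloos. Universality class of fluctuating pulled fronts. *Phys. Rev. Lett.* 86, 2001.

[TW] R. Tribe and N. Woodward. Stochastic order methods applied to stochastic travelling waves. *Electron. J. Probab.* 16, 2011.
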